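\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem*{TheoremA}{Theorem~\ref{th_failure}}
\newtheorem*{TheoremB}{Theorem~\ref{th_solvable}}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbf C}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\bb}{\mathfrak b}
\newcommand{\nn}{\mathfrak n}
\newcommand{\ab}{\mathfrak a}
\newcommand{\slt}{\mathfrak{sl}_2}
\newcommand{\Xh}{\widehat{\mathfrak X}}
\newcommand{\Oc}{\mathcal O}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Der}{Der}
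\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}

\title{The Third Lie Theorem Fails for Algebraic Lie Pseudogroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The third Lie theorem holds for analytic pseudogroups (Cartan) and for algebraic pseudogroups of finite dimension (Deligne). We prove that it is false for algebraic pseudogroups in general: there is a transitive Lie algebra, defined by linear equations with rational coefficients, that is not isomorphic to the Lie algebra of any transitive algebraic pseudogroup. The obstruction is found by reducing parallelisms modulo~$p$. We also prove that the theorem is true for all solvable transitive Lie algebras, and for all extensions of $\slt$ by a solvable ideal. No other simple Lie algebra of finite dimension has this property.

\medskip\noindent
{\it Key words:} Lie pseudogroup; $\mathcal D$-groupoid; parallelism; third Lie theorem; $p$-curvature

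\noindent
{\it Mathematics Subject Classification:} 58H05; 17B65; 12H05; 17B50
\end{abstract}

\section{Introduction}

The subject of this article is the third Lie theorem for algebraic Lie pseudogroups. These are the pseudogroups defined by algebraic partial differential equations, and they are the Galois groups of Malgrange's nonlinear differential Galois theory \cite{Mal01,Mal10}. The Lie algebra of a transitive algebraic pseudogroup is a transitive Lie algebra of formal vector fields, usually of infinite dimension. Is every transitive Lie algebra obtained in this way, up to isomorphism? We show that the answer is no, and that it is yes for solvable Lie algebras.

In finite dimension the answer is yes. Deligne proved that every finite-dimensional complex Lie algebra, algebraic or not, is the type of a regular parallelism on some algebraic variety; see \cite{Mal10} and \cite[Appendix~B]{BC}. The freedom to choose the variety is essential there. Bl\'azquez-Sanz and Casale \cite{BC} give the search for obstructions to the general theorem as the motivation for their study of parallelisms. Their results, extended in~\cite{ABC}, use a differential Galois group to decide, under hypotheses on the Lie algebra, when a finite-dimensional pseudogroup is isogenous to an algebraic group action. As far as we know, the realization problem in infinite dimension had remained open.

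For analytic pseudogroups the theorem is due to Cartan and holds in any dimension; see \cite{Gold,NR} for modern proofs. It rests on the Cartan--K\"ahler theorem, which has no algebraic counterpart. In the $C^\infty$ category, abelian ideals give counterexamples to the related integrability problem \cite{GS67,Conn}. They are also the source of our counterexample, with algebraic de Rham cohomology taking the place of Lewy's equation.

Our plan is the following. An algebraic realization of an extension of a semisimple Lie algebra~$\g$ produces a rational parallelism of type $\g$. For suitable extensions, certain $2$-forms must then have rational primitives along the foliations defined by several Borel subalgebras. We have no control over the variety or over the Galois group of the parallelism. Modulo~$p$, however, the $p$-curvature of any parallelism takes its values in an abelian subalgebra of $\g$. Its kernel is therefore large, and on this kernel the Cartier operator shows that one of the primitives cannot exist.

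Section~\ref{sec_pseudo} translates the problem into the language of Maurer--Cartan forms. Section~\ref{sec_p} contains two lemmas on parallelisms in characteristic~$p$. In Section~\ref{sec_counter} we construct the counterexample:

\begin{TheoremA}
Let $\g$ be a complex semisimple Lie algebra of rank at least $2$, not isomorphic to $\slt\times\slt$. There is a transitive Lie algebra $L$, an extension of $\g$ by an abelian ideal, such that:
\begin{itemize}\itemsep=0pt
\item[$(a)$] $L$ is the Lie algebra of formal solutions of a linear system with rational coefficients, and its isotropy subalgebra is the Lie algebra of a pro-algebraic group normalizing $L$;
\item[$(b)$] $L$ is not isomorphic to the Lie algebra of any transitive algebraic Lie pseudogroup, on any variety, nor to a quotient of such a Lie algebra.
\end{itemize}
\end{TheoremA}

The example is explicit; for $\g=\mathfrak{sl}_3$ it acts on a variety of dimension $21$. In Section~\ref{sec_solvable} we prove that nothing of the sort happens in rank $0$ or $1$. A \emph{transitive pair} $(L,K)$ is a transitive Lie algebra together with a pro-algebraic isotropy group (Definition~\ref{def_pair}).

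\begin{TheoremB}
Let $(L,K)$ be a transitive pair in $n$ variables. Assume that $L$ is solvable, or that it has a closed solvable ideal with quotient $\slt$. Then $(L,K)$ is realized by an algebraic Lie pseudogroup on a Zariski open subset of $\C^n$.
\end{TheoremB}

Thus, for $\g$ semisimple and different from $\slt\times\slt$, the third Lie theorem holds for all transitive extensions of $\g$ by a solvable ideal if and only if $\g$ has rank at most one. We do not decide the case of $\slt\times\slt$, and we do not consider intransitive pseudogroups.

Appendix~\ref{ApA} contains the facts on modules over transitive Lie algebras that are needed in Section~\ref{sec_solvable}, among them an Artin--Rees lemma.

\section{Pseudogroups and Maurer--Cartan forms}\label{sec_pseudo}

The material of this section is classical in the analytic setting \cite{GS64,GS66}. We include the proofs in order to make clear that they are algebraic.

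\subsection{Transitive Lie algebras}

Let $\Xh$ be the Lie algebra of formal vector fields in $t=(t_1,\ldots,t_n)$, and let $\Xh^j$, $j\geq0$, be the subalgebra of those whose $j$-jet at the origin vanishes. Let $\Gamma=\varprojlim\Gamma_j$ be the group of formal automorphisms of $(\C^n,0)$. A \emph{transitive Lie algebra} in $n$ variables is a closed subalgebra $L\subseteq\Xh$ such that $L+\Xh^0=\Xh$. The subalgebras $L^j=L\cap\Xh^j$ have finite codimension in $L$, they define its topology, and
\begin{equation}\label{eq_filtration}
[L^{j+1},L]\subseteq L^j.
\end{equation}
Morphisms of such Lie algebras are assumed to be continuous, and need not preserve $L^0$ or the number of variables. We write $L^\vee$ for the continuous dual of $L$.

\begin{Definition}\label{def_pair}
A transitive pair $(L,K)$ consists of a transitive Lie algebra $L$ and a closed pro-algebraic subgroup $K\subseteq\Gamma$ that normalizes $L$ and has Lie algebra $L^0$.
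\end{Definition}

\begin{Remark}\label{rem_pair}
Up to isomorphism, every transitive Lie algebra $L$ belongs to a transitive pair. Indeed, by the realization theorem of \cite{GS64}, $L$ is isomorphic to a transitive Lie algebra in $\dim L/L^1$ variables whose isotropy subalgebra is $L^1$. The elements of $L^1$ act nilpotently on $L/L^1$, so in the new variables they exponentiate to a pro-unipotent group.
\end{Remark}

\subsection{Algebraic Lie pseudogroups}

Let $M$ be a smooth irreducible complex variety of dimension $n$. Its formal frames $r\colon(\C^n,0)\to M$ form a principal $\Gamma$-bundle $RM=\varprojlim R_jM$. The canonical form $\sigma\colon T(RM)\to\Xh$ sends the tangent vector $r\circ(\mathrm{id}-\varepsilon Y)$, $\varepsilon^2=0$, to $Y$. It is $\Gamma$-equivariant and bijective on each tangent space, each of its continuous linear components is a regular form on some $R_jM$, and
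\begin{equation}\label{eq_MC}
\dd\sigma+\tfrac12[\sigma,\sigma]=0.
\end{equation}
We use $\sigma$ to identify the tangent spaces of $RM$ with $\Xh$. The groupoid of invertible $j$-jets from $M$ to $M$ is $\Aut_j(M)=(R_jM\times R_jM)/\Gamma_j$.

\begin{Definition}
A transitive algebraic Lie pseudogroup $\mathcal G$ on $M$ is a projective system of closed subgroupoids $\mathcal G_j\subseteq\Aut_j(M)$, with $\mathcal G_0=M\times M$ and with smooth surjective transition maps, whose ideal is stable under total derivatives.
\end{Definition}

Every transitive $\mathcal D$-groupoid in the sense of Malgrange is of this form over a dense Zariski open set; see \cite{Mal10} and \cite[Section~2]{ABC}. The preimage of $\mathcal G$ in $RM\times RM$ is an equivalence relation $\mathcal E$, invariant under the diagonal action of $\Gamma$. The total derivatives correspond to the diagonal action of the fields $\partial/\partial t_i$. So the last condition in the definition means that $(Y,Y)$ is tangent to $\mathcal E$ for every $Y\in\Xh$.

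Fix a frame $r_0$ and let $P=\varprojlim P_j$ be its equivalence class. It is a principal subbundle of $RM$, with some structure group $K\subseteq\Gamma$. The space $L=\sigma(T_{r_0}P)$ consists of the formal solutions of the linearized equations of $\mathcal G$, read in the frame $r_0$. It is the \emph{Lie algebra of} $\mathcal G$.

\begin{Lemma}\label{lem_P}
We have $\sigma(T_rP)=L$ for all $r\in P$.
\end{Lemma}

\begin{proof}
The fibers through $(r_0,r)$ of the two projections of $\mathcal E$ are $\{r_0\}\times P$ and $P\times\{r\}$. Hence $Y\in\sigma(T_rP)$ if and only if $(0,Y)$ is tangent to $\mathcal E$ at $(r_0,r)$, and $Y\in L$ if and only if $(Y,0)$ is. The sum of these two vectors is always tangent to $\mathcal E$.
\end{proof}

It follows from \eqref{eq_MC} and from the equivariance of $\sigma$ that $(L,K)$ is a transitive pair. We say that $\mathcal G$ \emph{realizes} $(L,K)$.

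\subsection{A realization criterion}

A \emph{Maurer--Cartan form} on $M$ with values in $L$ is an $L$-valued $1$-form that satisfies \eqref{eq_MC} and whose continuous linear components are regular. When $L=\g$ has finite dimension and the form $\omega$ is bijective on each tangent space, it defines a \emph{regular parallelism} $\rho\colon\g\to\mathfrak X[M]$ by $\omega(\rho(\xi))=\xi$. This is a Lie algebra morphism into the regular vector fields that trivializes $TM$.

\begin{Proposition}\label{prop_criterion}
Let $(L,K)$ be a transitive pair in $n$ variables and $M$ a smooth irreducible affine variety. Assume that there is a Maurer--Cartan form $\omega$ on $M$, with values in $L$, that induces an isomorphism $T_xM\to L/L^0$ at every point. Then $(L,K)$ is realized by an algebraic Lie pseudogroup on $M$.
\end{Proposition}

\begin{proof}
For $v\in\mathfrak X[M]$, consider the derivation $v+\omega(v)$ of $\C[M][[t]]$. The Maurer--Cartan equation says that $v\mapsto v+\omega(v)$ preserves brackets. By hypothesis, the $\C[M][[t]]$-module spanned by these derivations has a basis of the form $\partial/\partial t_i+v_i$, where the $v_i\in\mathfrak X[M][[t]]$ give a basis of $\mathfrak X[M]$ at $t=0$. The module is closed under brackets, so the elements of this basis commute. By Taylor's formula, each $f\in\C[M]$ is then the value at $t=0$ of a unique first integral $F\in\C[M][[t]]$. The ring morphism $f\mapsto F$ defines a regular section $s$ of $RM$ by $F(x,\cdot)=f\circ s(x)$. The equations $vF=-\omega(v)F$ mean that $s^*\sigma=\omega$.

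Let $P=s(M)\cdot K$. Since $K$ normalizes $L$ and has Lie algebra $L^0$, we have $\sigma(T_rP)=L$ for every $r\in P$. The groupoids $\mathcal G_j=(P_j\times P_j)/K_j$ are closed in $\Aut_j(M)$, and their transition maps are smooth and surjective. The associated relation is $\mathcal E=(P\times P)\cdot\Gamma$. At a point of $P\times P$ the vector $(Y,Y)$ is tangent to $\mathcal E$ for $Y\in L$ and for $Y\in\Xh^0$, hence for all $Y\in\Xh$. By $\Gamma$-invariance the same holds at every point of $\mathcal E$.
\end{proof}

\begin{Example}
Let $L$ be finite-dimensional. Deligne's theorem gives a variety with a regular parallelism of type $L$. Restricting its form to a subvariety of dimension $n$ transverse to $L^0$, we see that every transitive pair $(L,K)$ is realized.
\end{Example}

\section{Parallelisms in positive characteristic}\label{sec_p}

In this section $k$ is an algebraically closed field of characteristic $p>0$, and $\g$ is a restricted Lie algebra of dimension $d$ over $k$. Recall that $\xi\mapsto\xi^p-\xi^{[p]}$ is a $p$-semilinear map from $\g$ to the center of $U(\g)$ \cite[Chapter~V]{Jac}. The two tools below are versions of the $p$-curvature and of the Cartier operator \cite{Cartier,Katz}.

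\subsection{The $p$-curvature of a parallelism}

Let $\rho$ be a regular parallelism of type $\g$ on a smooth affine variety $X$ over $k$. We do not assume that $\rho$ respects $p$-th powers. Choose a closed point $x$ with local parameters $z_1,\ldots,z_d$ and put
\[
A=\Oc_{X,x}/\big(z_1^p,\ldots,z_d^p\big)\simeq k[z_1,\ldots,z_d]/\big(z_1^p,\ldots,z_d^p\big).
\]
All derivations of $\Oc_{X,x}$ descend to $A$, and $\rho$ identifies $\Der(A)$ with $A\otimes\g$. The only ideals of $A$ stable under $\Der(A)$ are $0$ and $A$, because every nonzero element has an iterated partial derivative that is a unit. Define
\[
\psi(\xi)=\rho(\xi)^p-\rho\big(\xi^{[p]}\big)\in\Der(A),\qquad\xi\in\g.
\]

\begin{Lemma}\label{lem_curvature}
The kernel of $\psi$ is a linear subspace of $\g$. Its codimension is the dimension of an abelian subalgebra of $\g$.
\end{Lemma}

\begin{proof}
As $k$ is perfect and $\psi$ is $p$-semilinear, the kernel and the image of $\psi$ are linear subspaces whose dimensions add up to $d$. The $\psi(\xi)$ come from central elements of $U(\g)$. So they commute with $\rho(\g)$ and with each other.

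Let $Z$ be a derivation that commutes with $\rho(\g)$, and let $z\in A\otimes\g$ be the corresponding element. Then
\begin{equation}\label{eq_rec}
\rho(\xi)z+[\xi,z]=0\qquad\text{for all }\xi\in\g,
\end{equation}
where the bracket of $\g$ is extended $A$-linearly. The ideal generated by the coordinates of $z$ is therefore stable under $\Der(A)$. Hence $z(x)=0$ implies $z=0$. If $Z'$ is another such derivation, then by \eqref{eq_rec} the bracket $[Z,Z']$ corresponds to
\[
Zz'-Z'z+[z,z']=-[z,z']+[z',z]+[z,z']=-[z,z'].
\]
It follows that $Z\mapsto z(x)$ maps $\psi(\g)$ injectively onto an abelian subalgebra of $\g$.
\end{proof}

Equation \eqref{eq_rec} says that the $\psi(\xi)$ are horizontal for the reciprocal connection of \cite{BC}. The computation of the bracket is the analog of \cite[Lemma~3.4]{BC}.

\subsection{The Cartier operator}

Let $\h\subseteq\g$ be a restricted subalgebra. We denote by $C^\bullet(\h,A)=\Lambda^\bullet\h^*\otimes A$ the Chevalley--Eilenberg complex. It is the de Rham complex along the foliation $\rho(\h)$. A \emph{toral character} of $\h$ is a linear form $\alpha$ that vanishes on $[\h,\h]$ and satisfies $\alpha(\xi^{[p]})=\alpha(\xi)^p$. The differential of a character of an algebraic group is an example.

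\begin{Lemma}\label{lem_cartier}
Let $\alpha$, $\beta$ be toral characters of $\h$. If $\alpha\wedge\beta$ is a coboundary in $C^\bullet(\h,A)$, then $\alpha\wedge\beta$ vanishes on $\h\cap\ker\psi$.
\end{Lemma}

\begin{proof}
For $\xi\in\h$, let $i_\xi$ be the contraction and $\mathcal L_\xi=\dd i_\xi+i_\xi\dd$ the Lie derivative. The operator $\mathcal L_\xi$ is the sum of two commuting operators, one on each factor of $\Lambda^\bullet\h^*\otimes A$. The action of $\h$ on $\Lambda^\bullet\h^*$ is restricted, so $\mathcal L_\xi^p-\mathcal L_{\xi^{[p]}}=1\otimes\psi(\xi)$. Put
\[
\kappa_\xi=i_\xi\mathcal L_\xi^{p-1}-i_{\xi^{[p]}}.
\]
This operator has degree $-1$, and $\dd\kappa_\xi+\kappa_\xi\dd=1\otimes\psi(\xi)$.

Assume $\alpha\wedge\beta=\dd\eta$ and let $\xi,\zeta\in\h\cap\ker\psi$. Then $\kappa_\xi$ and $\kappa_\zeta$ anticommute with $\dd$, and
\[
\kappa_\zeta\kappa_\xi(\alpha\wedge\beta)=\dd\kappa_\zeta\kappa_\xi\eta=0
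\]
because $\eta$ has degree one. On the other hand, $\alpha$ and $\beta$ are killed by all Lie derivatives. Therefore
\[
\kappa_\zeta\kappa_\xi(\alpha\wedge\beta)=(\alpha\wedge\beta)\big(\xi^{[p]},\zeta^{[p]}\big)=\big((\alpha\wedge\beta)(\xi,\zeta)\big)^p.\qedhere
\]
\end{proof}

\section{A Lie algebra with no algebraic pseudogroup}\label{sec_counter}

Throughout this section $\g$ is a complex semisimple Lie algebra of rank $r\geq2$, not isomorphic to $\slt\times\slt$. Let $G$ be the simply connected group, $\mathcal B$ the variety of Borel subalgebras, and $N=\dim\mathcal B$. We write $\nn$ for the nilradical of $\bb\in\mathcal B$. Let $\mu$ be the largest dimension of an abelian subalgebra of $\g$.

\subsection{Borel subalgebras in general position}

\begin{Lemma}\label{lem_mu}
We have $\mu<N+r-2$.
\end{Lemma}

\begin{proof}
The values of $\mu$ are known since Malcev, but a standard degeneration suffices. The abelian subalgebras of dimension $\mu$ form a projective variety. By Borel's fixed point theorem one of them, $\ab$, is normalized by a Borel subalgebra $\bb=\mathfrak t\oplus\nn$. It is a sum of root spaces and of a subspace of $\mathfrak t$. If $\ab$ contained a negative root vector $e_{-\gamma}$, it would contain $[e_\gamma,e_{-\gamma}]$, which does not commute with $e_{-\gamma}$. If it contained a nonzero $h\in\mathfrak t$, it would contain $e_\gamma$ for a positive root with $\gamma(h)\neq0$. Hence $\ab\subseteq\nn$ and $\mu\leq N$. This proves the lemma for $r\geq3$. If $r=2$, then $\g$ is simple, $\nn$ is not abelian, and $\mu<N$.
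\end{proof}

\begin{Lemma}\label{lem_general}
Let $W\subseteq\g$ be a subspace of codimension $\mu$. For $\bb$ in a dense open subset of $\mathcal B$, the image of $W\cap\bb$ in $\bb/\nn$ has dimension at least $2$.
\end{Lemma}

\begin{proof}
Let $W^\perp$ be the orthogonal of $W$ for the Killing form. Since $\bb^\perp=\nn$, the images of $W\cap\bb$ and of $W^\perp\cap\bb$ are each other's orthogonal in $\bb/\nn$. The set of those $\bb$ for which the conclusion fails is constructible; assume that it is dense. For such a $\bb$ the image of $W^\perp\cap\bb$ has codimension at most one in $\bb/\nn$. So it contains an element that is killed by at most one positive root.

Let $\g^\circ$ be the open set of those $x\in\g$ whose semisimple part $x_s$ has a centralizer of dimension at most $r+2$. Consider
\[
\mathcal I=\big\{(x,\bb)\colon x\in W^\perp\cap\bb\cap\g^\circ\big\}\subseteq W^\perp\times\mathcal B.
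\]
Over each $\bb$ as above, the fiber of $\mathcal I$ is a nonempty open subset of $W^\perp\cap\bb$, a space of dimension at least $r-1$. Thus $\dim\mathcal I\geq N+r-1$. On the other hand, a Borel subalgebra that contains $x$ contains $x_s$. The Borel subalgebras containing $x_s$ form finitely many copies of the flag variety of its centralizer, which has dimension at most one for $x\in\g^\circ$. Thus $\dim\mathcal I\leq\mu+1$. This contradicts Lemma~\ref{lem_mu}.
\end{proof}

\begin{Lemma}\label{lem_finite}
There is a finite family of triples $(B_i,\chi_i,\chi_i')$, $1\leq i\leq s$, each consisting of a Borel subgroup of $G$ and two of its characters, with the following property. Write $\bb_i$ for the Lie algebra of $B_i$, and $\alpha_i=\dd\chi_i$, $\beta_i=\dd\chi_i'$. For every subspace $W\subseteq\g$ of codimension at most $\mu$, there is an index $i$ such that $\alpha_i\wedge\beta_i$ does not vanish on $W\cap\bb_i$.
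\end{Lemma}

\begin{proof}
It suffices to consider the Grassmannian $\mathrm{Gr}$ of subspaces of codimension exactly $\mu$. Call $(W,\bb)$ good if the image of $W\cap\bb$ in $\bb/\nn$ has dimension at least $2$. This is a constructible condition. Let $Z\subseteq\mathrm{Gr}$ be constructible and nonempty. By Lemma~\ref{lem_general} the good pairs contain a dense open subset of $Z\times\mathcal B$. So, for general $\bb$, the set of those $W\in Z$ such that $(W,\bb)$ is not good has smaller dimension than $Z$. Starting from $Z=\mathrm{Gr}$, we obtain at most $1+\dim\mathrm{Gr}$ Borel subalgebras such that every $W$ forms a good pair with one of them. For each of them, take all pairs of elements of a basis of the character group.
\end{proof}

We fix such a family from now on.

\begin{Example}
For $\g=\mathfrak{sl}_3$ we have $\mu=2$ and $\dim\mathrm{Gr}=12$. There is one pair of characters for each Borel subgroup, so we may take $s=13$.
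\end{Example}

\subsection{The obstruction}

\begin{Theorem}\label{th_obstruction}
Let $\rho$ be a rational parallelism of type $\g$ on an irreducible complex variety $X$. There is an index $i$ such that $\alpha_i\wedge\beta_i$ has no rational primitive along the foliation $\rho(\bb_i)$; that is, it is not a coboundary in $C^\bullet(\bb_i,\C(X))$.
\end{Theorem}

\begin{proof}
Assume that $\alpha_i\wedge\beta_i=\dd\eta_i$ for all $i$. After shrinking $X$, we may assume that it is smooth and affine, that $\rho$ is a regular parallelism, and that the $\eta_i$ are regular. We regard $G$ as a Chevalley group over $\mathbf Z$. Choose a finitely generated subring $\Lambda\subset\C$ over which $X$ has a smooth affine model with a $\Lambda$-point, and over which the triples $(B_i,\chi_i,\chi_i')$, the parallelism $\rho$ and the cochains $\eta_i$ are defined. We may assume that $\rho$ trivializes the tangent bundle of the model, and that all our identities hold over $\Lambda$.

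For a morphism from $\Lambda$ to an algebraically closed field $k$, consider the two statements:
\begin{itemize}\itemsep=0pt
\item[(i)] $\g_k$ has no abelian subalgebra of dimension $\mu+1$;
\item[(ii)] for every subspace $W\subseteq\g_k$ of codimension $\mu$, some $\alpha_i\wedge\beta_i$ is nonzero on $W\cap\bb_{i,k}$.
\end{itemize}
Each of them says that a certain constructible subset of a Grassmannian over $\Lambda$ has no point over $k$. Both hold for $k=\C$. By Chevalley's theorem the images of these subsets in $\operatorname{Spec}\Lambda$ are constructible. They miss the generic point, so they miss some closed point. Hence (i) and (ii) hold for some morphism $\Lambda\to k=\overline{\mathbf F}_p$.

Over this field, $\g_k$ is restricted, the $\bb_{i,k}$ are restricted subalgebras, and $\alpha_i$, $\beta_i$ are toral characters. We apply Section~\ref{sec_p} at a closed point of $X_k$. By Lemma~\ref{lem_curvature} and (i), $\ker\psi$ has codimension at most $\mu$. By Lemma~\ref{lem_cartier}, every $\alpha_i\wedge\beta_i$ vanishes on $\bb_{i,k}\cap\ker\psi$. This contradicts~(ii).
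\end{proof}

\begin{Remark}
One Borel subgroup would not be enough. Let $B=TU$, and let $U^-$ be the opposite unipotent subgroup. The map $(y,u^-,u)\mapsto\exp(y)u^-u$ from $\mathfrak t\times U^-\times U$ to $G$ is transcendental, but the pullback of the Maurer--Cartan form is a regular parallelism form. Along the foliation defined by $\bb$, each character $\alpha$ has the regular primitive $\alpha(y)$. Replacing a torus by its Lie algebra in this way is the idea of Deligne's construction. Theorem~\ref{th_obstruction} shows that no construction can serve all the $B_i$ at once.
\end{Remark}

\subsection{The Lie equation}

For $\xi\in\g$, let $\xi^\ell$ be the left invariant vector field on $G$, and let $\bar\xi$ be the generator of the flow $g\mapsto\exp(-\varepsilon\xi)g$. The maps $\xi\mapsto\xi^\ell$ and $\xi\mapsto\bar\xi$ are Lie algebra morphisms with commuting images, and $\bar\xi(e)=-\xi^\ell(e)$.

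For each $i$, choose a maximal unipotent subgroup $U_i^-$ opposite to $B_i$. On the open set $U_i^-B_i$ define invertible regular functions by
\[
a_i(ub)=\chi_i(b),\qquad a_i'(ub)=\chi_i'(b).
\]
For $\zeta\in\bb_i$ we have $\zeta^\ell\log a_i=\alpha_i(\zeta)$ and $\zeta^\ell\log a_i'=\beta_i(\zeta)$. Call a function \emph{$i$-basic} if it is killed by $\zeta^\ell$ for all $\zeta\in\bb_i$. The regular functions
\[
p_i(\xi)=\bar\xi(\log a_i),\qquad q_i(\xi)=\bar\xi(\log a_i'),\qquad\xi\in\g,
\]
are $i$-basic. For $\xi\in\bb_i$ their values at $e$ are $-\alpha_i(\xi)$ and $-\beta_i(\xi)$.

Let $G^\star$ be the intersection of the open sets $U_i^-B_i$, and let $w_1,\ldots,w_s$ be coordinates on $\C^s$. Consider the following equations for a vector field $Y=Y_G+\sum_i\varphi_i\,\partial/\partial w_i$ on $G^\star\times\C^s$, where $Y_G$ is tangent to the first factor:
\begin{equation}\label{eq_Lie}
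\Big[\frac{\partial}{\partial w_i},Y\Big]=0,\qquad
\big[\xi^\ell,Y_G\big]=0\quad(\xi\in\g),\qquad
\zeta^\ell\varphi_i=\beta_i(\zeta)\frac{Y_Ga_i}{a_i}\quad(\zeta\in\bb_i).
\end{equation}
This is a linear system with regular coefficients. Its solutions, formal or local analytic, are the vector fields
\[
Y(\xi,f)=\bar\xi+\sum_{i=1}^s\big(p_i(\xi)\log a_i'+f_i\big)\frac{\partial}{\partial w_i},
\]
where $\xi\in\g$ and each $f_i$ is an arbitrary $i$-basic function on $G$. Since $\bar\xi p_i(\xi')-\bar\xi'p_i(\xi)=p_i([\xi,\xi'])$, we find $[Y(\xi,f),Y(\xi',f')]=Y([\xi,\xi'],f'')$ with
\begin{equation}\label{eq_bracket}
f_i''=\bar\xi f_i'-\bar\xi'f_i+p_i(\xi')q_i(\xi)-p_i(\xi)q_i(\xi'),
\end{equation}
and this function is $i$-basic. So \eqref{eq_Lie} defines a transitive sheaf of Lie algebras of vector fields.

Let $L$ be the Lie algebra of formal solutions of \eqref{eq_Lie} at $(e,0)$, with the determination $\log a_i'(e)=0$. Define continuous linear maps
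\[
\pi\colon L\to\g,\quad\pi(Y(\xi,f))=\xi,\qquad\qquad\lambda_i\colon L\to\C,\quad\lambda_i(Y(\xi,f))=f_i(e).
\]
The map $\pi$ is a surjective morphism with abelian kernel. If $\xi,\xi'\in\bb_i$, the first two terms of \eqref{eq_bracket} vanish at $e$. Hence
\begin{equation}\label{eq_key}
\lambda_i([Y,Y'])=-(\alpha_i\wedge\beta_i)(\pi Y,\pi Y')\qquad\text{for all }Y,Y'\in\pi^{-1}(\bb_i).
\end{equation}

\begin{Theorem}\label{th_failure}
The transitive Lie algebra $L$ is an extension of $\g$ by an abelian ideal, and:
\begin{itemize}\itemsep=0pt
\item[$(a)$] $L$ is the Lie algebra of formal solutions of a linear system with rational coefficients, and it belongs to a transitive pair $(L,K)$;
\item[$(b)$] $L$ is not isomorphic to the Lie algebra of any transitive algebraic Lie pseudogroup, nor to a quotient of such a Lie algebra.
\end{itemize}
\end{Theorem}

\begin{proof}
(a) The system is \eqref{eq_Lie}. The isotropy subalgebra consists of the $Y(0,f)$ with $f_i(e)=0$. For $K$ we take the pro-unipotent group of the maps $(g,w)\mapsto(g,w+f(g))$, with the same $f$.

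(b) Let $\mathcal G$ be a transitive algebraic Lie pseudogroup with Lie algebra $L'$, and let $\phi\colon L'\to L$ be a surjective morphism. By Lemma~\ref{lem_P}, $\Sigma=\phi\circ\sigma$ is an $L$-valued form on $P=\varprojlim P_j$. It is surjective on every tangent space, and it satisfies \eqref{eq_MC}. The forms
\[
\omega=\pi\circ\Sigma,\qquad\eta_i=\lambda_i\circ\Sigma
\]
have finitely many components, so they come from regular forms on one of the smooth varieties~$P_j$. There $\omega$ is a pointwise surjective Maurer--Cartan form with values in $\g$. If two tangent vectors $v$, $v'$ at a point satisfy $\omega(v),\omega(v')\in\bb_i$, then \eqref{eq_MC} and \eqref{eq_key}, applied to lifts of $v$ and $v'$ to $P$, give
\[
\dd\eta_i(v,v')=(\alpha_i\wedge\beta_i)(\omega(v),\omega(v')).
\]
Choose a smooth irreducible locally closed subvariety $X\subseteq P_j$ of dimension $\dim\g$ that is transverse to $\ker\omega$. Then $\omega$ defines a regular parallelism of type $\g$ on $X$. For every $i$, the form $\eta_i$ is a regular primitive of $\alpha_i\wedge\beta_i$ along the foliation defined by $\bb_i$. This contradicts Theorem~\ref{th_obstruction}.
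\end{proof}

\begin{Remark}
The system \eqref{eq_Lie} is the linearization of the analytic pseudogroup of the maps
\[
(g,w)\mapsto\Big(\gamma g,\ w_i+\log\frac{a_i(\gamma g)}{a_i(g)}\,\log a_i'(g)+f_i(g)\Big),
\]
where $\gamma\in G$ and $f_i$ is $i$-basic. Its nonlinear equations contain logarithms. The theorem says that no change of coordinates or of variety makes these equations algebraic.
\end{Remark}

\begin{Remark}
Suppose that the Malgrange pseudogroup of an algebraic foliation is transitive. The transverse Lie algebra of the foliation is the quotient of the Lie algebra of this pseudogroup by the ideal of vector fields tangent to the leaves. By Theorem~\ref{th_failure}(b) it is never isomorphic to $L$. So the inverse problem of nonlinear differential Galois theory has no solution for $L$, although $L$ has algebraic determining equations and algebraic isotropy.
\end{Remark}

\section{Solvable extensions}\label{sec_solvable}

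In this section and in Appendix~\ref{ApA}, $L$ denotes a quotient of a transitive Lie algebra by a closed ideal. It inherits a filtration by open subalgebras $L^j$ satisfying \eqref{eq_filtration}.

An $L$-module is \emph{discrete} if each of its vectors is killed by some $L^j$. By \eqref{eq_filtration}, the vectors with this property form a submodule of any $L$-module. For the same reason, the continuous dual of a closed ideal of $L$ is discrete. The discrete modules form a Grothendieck category $\mathcal C(L)$, so they have injective hulls. Injectivity and $\Ext$ groups refer to this category.

\subsection{Polynomial models}

Let $L$ act on $U(L)^*$ by $(\xi f)(u)=f(u\xi)$, and let $\Oc(L)$ be the largest discrete submodule. With the product dual to the coproduct of $U(L)$, it is a commutative algebra on which $L$ acts by derivations. It is the union of Blattner's algebras of formal functions on the spaces $L/L^j$~\cite{Blattner}. For a discrete module $V$, evaluation at $1$ gives $\operatorname{Hom}_L(V,\Oc(L))=V^*$. Hence $\Oc(L)$ is injective.

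For an $L$-stable subalgebra $A\subseteq\Oc(L)$ there is an $A$-linear map
\[
\delta\colon\ \Omega^1_A\to A\otimes L^\vee,\qquad\dd f\mapsto(\xi\mapsto\xi f).
\]

\begin{Definition}
A polynomial model of $L$ is a pair of $L$-stable unital subalgebras $I\subseteq A\subseteq\Oc(L)$ such that:
\begin{itemize}\itemsep=0pt
\item[(1)] $A$ is a polynomial ring, possibly in infinitely many variables, and $\delta$ is bijective for $A$;
\item[(2)] $\Ext^2(V,I)=0$ for every discrete module $V$.
\end{itemize}
\end{Definition}

Condition (1) says that $L$ parallelizes the affine space $\operatorname{Spec}A$. Condition (2) is what will allow us to pass to extensions of $L$. The zero Lie algebra has the model $I=A=\C$.

\subsection{The $\slt$ case}

\begin{Proposition}\label{prop_sl2}
The Lie algebra $\slt$ has a polynomial model.
\end{Proposition}

\begin{proof}
On $A=\C[w,y,v]$ consider the vector fields
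\[
e=\partial_w,\qquad h=-2w\partial_w+\partial_y+2v\partial_v,\qquad f=-w^2\partial_w+w\partial_y+(1+2wv)\partial_v.
\]
They satisfy $[h,e]=2e$, $[h,f]=-2f$ and $[e,f]=h$, and their determinant is $1$. Write $U=U(\slt)$. The map $F\mapsto(u\mapsto(uF)(0))$ embeds $A$ in $\Oc(\slt)=U^*$, and condition (1) holds.

The subalgebra $I=\C[w,y]$ is stable. The Casimir element $z=h^2+2h+4fe$ acts on it as $\partial_y(\partial_y+2)$. So $z$ is surjective and locally nilpotent on $I$, with kernel $\C[w]$. Let $U_0=U/zU$. Since $z$ is central, is not a zero divisor and is surjective on $I$, change of rings gives
\[
\Ext^q_U(V,I)=\Ext^q_{U_0}(V,\C[w])
\]
for every $U_0$-module $V$.

By the Beilinson--Bernstein theorem \cite{BB}, taking global sections is an equivalence from quasi-coherent $\mathcal D$-modules on the projective line to $U_0$-modules. The module $\C[w]$ corresponds to the direct image of the structure sheaf of the affine line. If $\mathcal V$ corresponds to $V$, adjunction identifies the right-hand side above with $\Ext^q_D(\mathcal V(\mathbb A^1),\C[w])$, where $D$ is the first Weyl algebra. This group vanishes for $q\geq2$ because $D$ has global dimension one \cite{Rinehart}. Thus $\Ext^2_U(V,I)=0$ whenever $V$ is killed by a power of $z$.

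Now let $V$ be finitely generated and without $z$-torsion. The exact sequence $0\to V\to V\to V/zV\to0$ shows that $z$ is injective on $\Ext^2_U(V,I)$. But $V$ has a resolution by free modules of finite rank, so this group is a subquotient of a finite sum of copies of $I$, and $z$ is locally nilpotent on it. Hence it vanishes. Every finitely generated module is an extension of a module without $z$-torsion by a module killed by a power of $z$. So $\Ext^2_U(V,I)=0$ for all finitely generated $V$, and therefore for all $V$ by Baer's criterion.
\end{proof}

\subsection{Abelian extensions}

\begin{Proposition}\label{prop_extension}
Let $\ab$ be a closed abelian ideal of $L$. If $L_1=L/\ab$ has a polynomial model, then so does $L$.
\end{Proposition}

\begin{proof}
Let $I_1\subseteq A_1$ be a model of $L_1$. We identify $\Oc(L_1)$ with the algebra of $\ab$-invariants in $\Oc(L)$. Since $\Oc(L_1)$ is injective in $\mathcal C(L_1)$, condition (2) implies that $\Oc(L_1)/I_1$ is injective in $\mathcal C(L_1)$.

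Let $F$ be the space of those $f\in\Oc(L)$ such that $mf\in\C$ for all $m\in\ab$. It is an $L$-submodule, and $f\mapsto(m\mapsto mf)$ is an $L$-linear map $F\to\ab^\vee$ with kernel $\Oc(L_1)$.

This map is surjective. Given $\nu\in\ab^\vee$, choose $j$ such that $\nu$ vanishes on $\ab\cap L^j$, and put $\h=L^{j+1}+\ab$. By \eqref{eq_filtration}, the formula $\chi(\xi+m)=\nu(m)$, for $\xi\in L^{j+1}$ and $m\in\ab$, defines a character of $\h$. Let $f_0$ be the linear form on $U(\h)$ that is equal to $\chi$ on $\h$ and vanishes on $1$ and on products of two or more elements of $\h$. The Poincar\'e--Birkhoff--Witt monomials in a complement of $\h$ are a basis of $U(L)$ as a right $U(\h)$-module. Extend $f_0$ by zero on the summands of the monomials other than $1$. The resulting form $f$ satisfies $xf=\chi(x)\cdot1$ for all $x\in\h$. So $f$ belongs to $F$ and maps to $\nu$.

The ideal $\ab$ acts trivially on $F/I_1$. We have therefore an exact sequence in $\mathcal C(L_1)$,
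\[
0\to\Oc(L_1)/I_1\to F/I_1\to\ab^\vee\to0,
\]
and it splits because its first term is injective. Lifting a splitting, we get a linear map $u\colon\ab^\vee\to\Oc(L)$ such that
\begin{equation}\label{eq_u}
m\,u(\nu)=\nu(m),\qquad\xi\,u(\nu)-u(\xi\nu)\in I_1,\qquad m\in\ab,\quad\xi\in L.
\end{equation}
By the first relation, $\ab$ acts on polynomials in the $u(\nu)$ with coefficients in $\Oc(L_1)$ by partial derivatives. Differentiating a relation of minimal degree, we see that $u$ induces an embedding $\Oc(L_1)\otimes\Sym(\ab^\vee)\subseteq\Oc(L)$. By the second relation, the subalgebras
\[
I=I_1\otimes\Sym(\ab^\vee),\qquad A=A_1\otimes\Sym(\ab^\vee),\qquad Q=\Oc(L_1)\otimes\Sym(\ab^\vee)
\]
are $L$-stable.

The algebra $A$ is a polynomial ring, and $\Omega^1_A$ is the direct sum of $A\otimes_{A_1}\Omega^1_{A_1}$ and $A\otimes\dd u(\ab^\vee)$. The map $\delta$ sends the first summand isomorphically onto $A\otimes L_1^\vee$. By \eqref{eq_u} it sends the second one isomorphically onto the quotient $A\otimes\ab^\vee$ of $A\otimes L^\vee$. This proves (1).

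Finally, Proposition~\ref{prop_injective} applies to $Q$ and to $Q/I=(\Oc(L_1)/I_1)\otimes\Sym(\ab^\vee)$. Both modules are therefore injective in $\mathcal C(L)$. So $I$ has an injective resolution of length one, which proves~(2).
\end{proof}

\subsection{The realization theorem}

\begin{Theorem}\label{th_solvable}
Let $(L,K)$ be a transitive pair in $n$ variables. Assume that $L$ is solvable, or that it has a closed solvable ideal with quotient $\slt$. Then $(L,K)$ is realized by an algebraic Lie pseudogroup on a Zariski open subset of $\C^n$.
\end{Theorem}

\begin{proof}
The closures of the terms of the derived series of the solvable ideal form a finite chain of closed ideals of $L$ with abelian successive quotients. By Propositions~\ref{prop_sl2} and~\ref{prop_extension}, $L$ has a polynomial model $I\subseteq A$.

The restriction of $\delta^{-1}$ to $L^\vee$ is an $L$-valued $1$-form $\omega$ on $\operatorname{Spec}A$, whose value on the vector field defined by $\xi\in L$ is $\xi$. It satisfies the Maurer--Cartan equation: this holds on each pair of such vector fields, and these pairs determine a $2$-form because $\Omega^2_A\simeq A\otimes\Lambda^2L^\vee$.

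The $n$ components of $\omega$ modulo $L^0$ are linearly independent at the origin. So we can set all but $n$ suitably chosen variables of $A$ equal to zero and keep them independent. We obtain a Maurer--Cartan form on $\C^n$, all of whose components are polynomial. It induces an isomorphism $T_x\C^n\to L/L^0$ at each point of a nonempty principal open set. We conclude by Proposition~\ref{prop_criterion}.
\end{proof}

\begin{Corollary}
Let $\g$ be a finite-dimensional complex semisimple Lie algebra, possibly zero, and not isomorphic to $\slt\times\slt$. The following statements are equivalent:
\begin{itemize}\itemsep=0pt
\item[$(1)$] every transitive Lie algebra that has a closed solvable ideal with quotient $\g$ is isomorphic to the Lie algebra of a transitive algebraic Lie pseudogroup;
\item[$(2)$] the rank of $\g$ is at most one.
\end{itemize}
\end{Corollary}

\begin{proof}
Theorem~\ref{th_failure} gives $(1)\Rightarrow(2)$. Remark~\ref{rem_pair} and Theorem~\ref{th_solvable} give the converse.
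\end{proof}

\appendix

\section{Discrete modules}\label{ApA}

For finite-dimensional Lie algebras, the use of the Artin--Rees property to control injective hulls is classical; see \cite{Levasseur,Dahlberg}. We adapt it to infinite dimension by means of a chain condition that goes back, in dual form, to Guillemin \cite{Guillemin}. We keep the conventions of Section~\ref{sec_solvable}. We fix a closed abelian ideal $\ab\subseteq L$ and write $\ab^j$ for the span in $U(L)$ of the products of $j$ elements of~$\ab$. If $V$ is an $L$-module, then $\ab^jV$ and $\{v\in V\colon\ab^jv=0\}$ are submodules.

\begin{Lemma}\label{lem_noeth}
Let $V$ be a module over any Lie algebra $\mathfrak l$. If $V$ is generated by finitely many vectors whose annihilators have finite codimension in $\mathfrak l$, then $V$ is Noetherian.
\end{Lemma}

\begin{proof}
It suffices to treat $V=U(\mathfrak l)/U(\mathfrak l)\h$, where $\h$ is a subalgebra of finite codimension. For the Poincar\'e--Birkhoff--Witt filtration, $\operatorname{gr}V=\Sym(\mathfrak l/\h)$ is a polynomial ring in finitely many variables. The graded space of a submodule is an ideal of this ring, and nested submodules with the same ideal are equal.
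\end{proof}

\begin{Lemma}[Artin--Rees]\label{lem_AR}
Let $V$ be a finitely generated discrete $L$-module and $V'$ a submodule. There is an integer $c$ such that $\ab^jV\cap V'\subseteq\ab^{j-c}V'$ for all $j\geq c$.
\end{Lemma}

\begin{proof}
Let $\tau$ be an indeterminate. The semidirect product $\mathfrak l=L\ltimes\ab\tau$ acts on the graded space $R=\bigoplus_j(\ab^jV)\tau^j$. This module is generated by a finite set of generators of $V$, placed in degree zero, and their annihilators in $\mathfrak l$ have finite codimension. By Lemma~\ref{lem_noeth}, the submodule $\bigoplus_j(\ab^jV\cap V')\tau^j$ is generated by homogeneous elements of degree at most some $c$. The claim follows because $U(\mathfrak l)=U(\ab\tau)U(L)$.
\end{proof}

\begin{Proposition}\label{prop_injective}
Let $Q$ be a discrete $L$-module, and let $J=Q^{\ab}$ be its submodule of $\ab$-invariants. Assume that $J$ is injective in $\mathcal C(L/\ab)$. Assume also that, as an $\ab$-module, $Q$ is isomorphic to $J\otimes\Sym(\ab^\vee)$, where $\ab$ acts on the second factor by derivations with constant coefficients. Then $Q$ is injective in $\mathcal C(L)$.
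\end{Proposition}

\begin{proof}
Let $E$ be an injective hull of $Q$ in $\mathcal C(L)$. We must show that $E=Q$.

First, every vector of $E$ is killed by a power of $\ab$. Let $V\subseteq E$ be a finitely generated submodule. By Lemma~\ref{lem_noeth}, $V'=V\cap Q$ is finitely generated. Each vector of $Q$ is killed by a power of $\ab$, so $\ab^iV'=0$ for some $i$. By Lemma~\ref{lem_AR}, the submodule $\ab^jV$ meets $Q$ trivially for large $j$. Since $E$ is an essential extension of $Q$, we get $\ab^jV=0$.

Next, $E^{\ab}$ is an essential extension of $J$ in $\mathcal C(L/\ab)$. As $J$ is injective, $E^{\ab}=J$.

Finally, we show by induction on $j$ that a vector $x\in E$ with $\ab^jx=0$ lies in $Q$. We have just seen the case $j=1$. For $j>1$, the induction hypothesis gives $mx\in Q$ for all $m\in\ab$. The map $m\mapsto mx$ vanishes on an open subspace, so it is an element of $J\otimes\Sym(\ab^\vee)\otimes\ab^\vee$. In other words, it is a polynomial $1$-form on $\ab$ with values in $J$, involving finitely many variables. It is closed because $\ab$ is abelian. By the polynomial Poincar\'e lemma there is $q\in Q$ with $mq=mx$ for all $m\in\ab$. Then $x-q\in E^{\ab}=J$, and $x\in Q$.
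\end{proof}

\end{document}
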